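# Exact Singularity of the Threshold in Energy-Weighted Site Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study site percolation on the square lattice with an energy $\varepsilon$ for each pair of adjacent occupied sites. Recent simulations and small-cell renormalization suggested that the threshold $p_c$ and the exponent $\nu$ vary smoothly with $\varepsilon$. We prove that both are singular at $\varepsilon_c=-2\ln(1+\sqrt2)$, and we determine the singularity of the threshold. As $\varepsilon\downarrow\varepsilon_c$, it exceeds $1/(1+e^{-2\varepsilon})$ by $(\varepsilon-\varepsilon_c)^{5/2+o(1)}$, and the critical density exceeds $1/2$ by $(\varepsilon-\varepsilon_c)^{3/4+o(1)}$. Equivalently, the field at which Ising spin clusters percolate vanishes as $(T-T_c)^{5/2+o(1)}$, rather than with the gap exponent $15/8$. The proof compares the effect of the field with that of diagonal connections. We also show that the finite-size exponent $\nu$ is $1/2$ for every $\varepsilon<\varepsilon_c$, is $8/15$ at $\varepsilon_c$, and is at least $1$ for $|\varepsilon|<|\varepsilon_c|$.

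## I. INTRODUCTION

Percolation describes the appearance of long-range connectivity in a random medium. When the occupied sites interact, the medium has a thermal transition as well as a geometric one, and a basic question is how the two meet.

Sircar and Ramola [1] studied this competition in energy-weighted site percolation (EWSP). Using Monte Carlo simulations and Kadanoff blocks, they reported a smoothly shifting threshold $p_c(\varepsilon)$, and an exponent $\nu(\varepsilon)$ that moves continuously from $1/2$ at $\varepsilon=-\infty$, through $4/3$, towards $1$ at $\varepsilon=+\infty$.

The model is the Ising lattice gas [2], so its threshold is a critical field $h_c(T)$. It is known rigorously that $h_c=0$ for $T\le T_c$, that $h_c>0$ for $T>T_c$, and that the transition above $T_c$ is sharp [3,4]. Scaling relations at fixed $T>T_c$ are treated in Ref. [5]. Renormalization arguments identify the fixed point that governs spin clusters at $T_c$ [6,7], and its irrelevant connectivity exponent $-5/8$ [8]. Delfino's field theory [9] places the percolation line at zero field in the scaling limit, which amounts to the prediction $h_c=o((T-T_c)^{15/8})$. Recent work concerns near-critical interfaces [10] and a heuristic route to Cardy's formula on the triangular lattice [11], where $h_c$ vanishes identically. To our knowledge, the exponent of $h_c$ on the square lattice has not been determined.

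In this work, we prove that this exponent is $5/2$. The mechanism is as follows. At zero field, occupied and empty sites differ only in that empty sites block connections across diagonals. At the thermal correlation length $\xi\sim(T-T_c)^{-1}$ this asymmetry has strength $\xi^{-5/8}$, while a field has strength $h\xi^{15/8}$. The two balance when $h\sim\xi^{-5/2}$.

To make this a proof, we compare two partial derivatives, following Aizenman and Grimmett [12]. We estimate them through pivotal probabilities, in the spirit of Kesten [13] and of Duminil-Copin and Manolescu [14]. Interpolation by random face centers is familiar from independent percolation [15]. The specific heat, which we use to compare near-critical and critical measures, also plays a role in Ref. [10].

The paper is organized as follows. Section II defines the model and states the results and the published inputs. Section III collects local estimates. Section IV derives a recursion for pivotal probabilities, and Sec. V computes the response to the field. Section VI obtains the exponents. A planar separation argument is proved in the Appendix.

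## II. THE MODEL

### A. Definitions and results

A configuration $n_x\in\{0,1\}$ has weight $\exp(\mu\sum_x n_x-\varepsilon\sum_{\langle xy\rangle}n_xn_y)$, where $e^\mu=p/(1-p)$. With $\sigma_x=2n_x-1$, this is the Ising weight $\exp(\beta\sum\sigma_x\sigma_y+h\sum\sigma_x)$ with

$$\beta=-\varepsilon/4,\qquad h=\mu/2-\varepsilon. \tag{1}$$

The critical coupling $\beta_c=\frac12\ln(1+\sqrt2)$ corresponds to $\varepsilon_c\approx-1.7627$. For $\varepsilon\le0$, let $p_c$, or equivalently $h_c$, be the threshold for an infinite nearest-neighbor cluster of occupied sites. By Refs. [3,4], $p_c=1/(1+e^{-2\varepsilon})$ for $\varepsilon\le\varepsilon_c$.

Our main result is that, as $\varepsilon\downarrow\varepsilon_c$,

$$\boxed{\ \ln\frac{p_c(\varepsilon)}{1-p_c(\varepsilon)}=2\varepsilon+(\varepsilon-\varepsilon_c)^{5/2+o(1)}.\ } \tag{2}$$

In particular, $p_c$ is not three times differentiable at $\varepsilon_c$. The density of occupied sites at threshold satisfies

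$$\rho_c(\varepsilon)=\tfrac12+(\varepsilon-\varepsilon_c)^{3/4+o(1)}. \tag{3}$$

On the $L\times L$ torus, let $f\in\{0,1,2\}$ be the number of independent directions in which occupied paths wrap. The wrapping probability $W_L=\langle f\rangle/2$ has maximal slope of order $L^{1/\nu}$ under the finite-size scaling used in Ref. [1]. We show that, with constants depending on $\varepsilon$,

$$\max_\mu\partial_\mu W_L\ \begin{cases}\asymp L^2,&\varepsilon<\varepsilon_c,\\ \asymp L^{15/8},&\varepsilon=\varepsilon_c,\\ \le CL,&|\varepsilon|<|\varepsilon_c|.\end{cases} \tag{4}$$

Here $\asymp$ denotes equality up to constant factors. The exponents in Eq. (4) are those expected from Refs. [6,7]. We include the short proof because it excludes a continuous $\nu(\varepsilon)$.

### B. Diagonal connections and pivotal sets

Tile the torus with an octagon for each site and a small square for each face, so that three tiles meet at every corner. Color the octagons by $\sigma$. Color the squares independently, $+$ with probability $s$ and $-$ otherwise. The boundaries between the colors, called interfaces, are disjoint simple loops. At $s=0$ the $+$ regions are exactly the EWSP clusters.

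Write $P$ and $E$ for the law and expectation of this coloring $\omega$. Let $V^\pm$ be the subspace of the first homology of the torus spanned by closed $\pm$ paths, and put $f=\dim V^+$. This is an increasing function of $\omega$.

If some interface is noncontractible, $V^+$ and $V^-$ both equal the line it spans. Otherwise one is the whole space and the other is zero. Hence $V^-=(V^+)^\perp$ for the intersection form, and $f(\omega)+f(-\omega)=2$. The function $F(s,h)=Ef$ therefore satisfies

$$F(1/2,0)=1. \tag{5}$$

For a set $S$ of tiles, let $f_S^\pm$ be the value of $f$ after $S$ is colored $\pm$. We call $S$ *pivotal* if $f_S^+>f_S^-$. We use two facts.

- **(T1)** $S$ is pivotal if and only if there are closed paths $\Gamma^+$ and $\Gamma^-$, with nonzero intersection number, such that $\Gamma^\pm$ has color $\pm$ outside $S$. This follows from $V^-=(V^+)^\perp$.
- **(T2)** Filling a contractible monochromatic circuit with its own color does not change $f$, because paths through its interior can be diverted along it.

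Let $B_r(x)$ be the disc of radius $r$ about a site $x$, identified with the tiles that meet it, and let $B_r=B_r(0)$. Define

$$\Pi(r)=P(B_r\text{ is pivotal}),\qquad D^\pm(r)=E\,|f^\pm_{B_r}-f|.$$

Then $\Pi$ is increasing and $\Pi\le D^++D^-\le2\Pi$. Let $A(m,r)$ be the event that four paths of alternating colors cross $B_r\setminus B_m$.

### C. Known results used

Besides the FKG, Griffiths and GHS inequalities and the Fortuin–Kasteleyn (FK) representation, we use the following results. Let $\theta_r$ be the zero-field magnetization at the center of $B_r$ with $+$ boundary spins.

**(a) Sharpness** [4]. For $0<\beta<\beta_c$, connections by $+$ sites decay exponentially if $h<h_c$. Connections by $-$ sites, with diagonal steps allowed, decay exponentially if $h>h_c$. The influence of boundary conditions also decays exponentially. Consequently, as $L\to\infty$, $F(0,h)\to0$ for $h<h_c$ and $F(0,h)\to2$ for $h>h_c$.

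**(b) Critical crossings** [16,17]. At $\beta_c$, the FK crossing probability of a discrete topological rectangle is bounded away from $0$ (from $1$) if its extremal length is bounded above (below), for all boundary conditions. If two opposite sides are free and at bounded extremal distance, they are joined by a nearest-neighbor path of $-$ spins with probability bounded below, even with $+$ spins on the other sides [17, Cor. 1.7]. Both $\theta_r$ and the FK one-arm probability are $\asymp r^{-1/8}$.

**(c) General crossings** [18, Thm. 1 and Comment 1]. Consider a positively associated planar percolation with the symmetries of $\mathbb Z^2$. A lower bound on crossings of rectangles in the short direction gives a model-independent lower bound in the long direction.

**(d) Four arms.** At $\beta_c$, let $\pi_c(m,r)$ be the probability of four alternating spin paths across $B_r\setminus B_m$. For fixed large $m$, $\pi_c(m,r)=r^{-21/8+o(1)}$ [19, Thm. 1.2]. Also, $\pi_c(m,r')\asymp\pi_c(m,r)\pi_c(r,r')$ for $m<r<r'$ ([19, Prop. 5.5], [20, Thm. 3.8]). With $+$ boundary conditions, the macroscopic interfaces converge to the simple disjoint loops of nested $\mathrm{CLE}_3$. All ways of resolving checkerboard faces give asymptotically the same loops [21, Thm. 6].

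**(e) Exact solution.** Put $t=\beta_c-\beta$. At $h=0$, the energy variance on an $n\times n$ torus is at most $Cn^2\ln n$ when $n|t|\le1$ [22]. For $0<t\le\beta_c$, $\langle\sigma_0\sigma_x\rangle\le e^{-ct|x|}$, and the susceptibility is $\chi\asymp t^{-7/4}$ [23]. The Simon–Lieb inequality [24] then gives $\theta_r\le Cre^{-ctr}$.

**(f) Boundary influence** [25]. For a ferromagnet in arbitrary site-dependent fields, the values of $\langle\sigma_0\rangle$ in $B_r$ with $+$ and with $-$ boundary spins differ by at most $2\theta_r$.

## III. ESTIMATES NEAR THE CORRELATION LENGTH

In Secs. III–V, $t>0$ is small and

$$0\le s\le\tfrac12,\qquad 0\le h\le t^{9/4},\qquad L\ge t^{-2}. \tag{6}$$

We use two lengths, one on each side of the correlation length:

$$\ell=\frac1{t\ln(1/t)},\qquad R=\frac{\ln^2(1/t)}{t}.$$

All radii are $O(R)$ and exceed a large constant. Constants $c,C>0$ do not depend on $t,s,h,L$ or the radii. Terms $o(1)$ vanish as $t\to0$, uniformly in the range (6). Since $hR^2\to0$, removing the field inside any of our discs changes conditional probabilities by a bounded factor.

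### A. Mixing and comparison with the critical point

For every event $H$ in $B_r$ and any colorings $\zeta,\zeta'$ outside $B_{2r}$,

$$P(H\mid\zeta)\le C\,P(H\mid\zeta'). \tag{7}$$

To see this, set $h=0$. Let $Z(\alpha,\zeta)$ be the partition function of the annulus with inner spins $\alpha$ and outer spins $\zeta$. By FKG, the cross-ratio below is increasing in $\alpha$ and in $\zeta$, so

$$1\le\frac{Z(\alpha,\zeta)Z(-,-)}{Z(\alpha,-)Z(-,\zeta)}\le\left[\frac{Z(+,+)}{Z(+,-)}\right]^2 .$$

The ratio $Z(+,-)/Z(+,+)$ is the wired FK probability that no open path crosses the annulus. It is at least $c$, by (b) and monotonicity in $\beta$. Thus $Z$ factorizes up to constants, which proves Eq. (7). The argument also applies at $(\beta_c,0)$ for all large $r$.

Let $P_c$ be the zero-field critical measure in the plane, with the same $s$. For events $H$ in $B_r$ with $r=O(\ell)$,

$$cP_c(H)-o(1)\le P(H)\le CP_c(H)+o(1). \tag{8}$$

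Indeed, Eq. (7) lets us replace both measures by zero-field measures on a torus of side $n=\lceil5r\rceil$. The sum of their two relative entropies is $t$ times the integral of the energy variance over $[\beta,\beta_c]$. By (e), this is at most $Ct^2n^2\ln n=o(1)$. Pinsker's inequality gives Eq. (8).

We realize FK clusters by marking each lattice edge independently with probability $1-e^{-2\beta}$. An edge is open if it is marked and its spins agree. Equations (7) and (8) remain true for events involving marks, since the marks add only $O(t^2n^2)$ to the relative entropy.

### B. Four arms

For each fixed $K\ge2$, all $m_0(K)\le m=O(\ell)$ and all sufficiently small $t$,

$$cK^{-21/8}\le P(A(m,Km))\le CK^{-21/8}, \tag{9}$$

where $c$ and $C$ do not depend on $K$.

By Eq. (8), it suffices to treat $P_c$. Factor $\pi_c(m,K^jm)$ into $j$ annuli using (d), take $j$th roots, and let $j\to\infty$. This gives

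$$\liminf_{m}\pi_c(m,Km)\le CK^{-21/8},\qquad \limsup_{m}\pi_c(m,Km)\ge cK^{-21/8}.$$

Now let $\pi$ and $\pi'$ each denote either $\pi_c$ or the critical four-arm probability with arbitrary prescribed face colors. Let $q$ be the probability that $\mathrm{CLE}_3$ in the disc of radius $10K$ crosses $\{1/2<|x|<2K\}$ at least four times. Equation (7) and the convergence in (d) give

$$\limsup_m\pi(m/4,4Km)\le Cq\le C'\liminf_m\pi'(m,Km).$$

The second inequality includes nearest-neighbor arms, since the two extreme resolutions of an interface are bordered by nearest-neighbor $+$ and $-$ paths respectively. Taking first $\pi'=\pi_c$ and then $\pi=\pi_c$ proves both bounds in Eq. (9).

### C. Adding circuits

Given any coloring outside $B_{4r}$, a $-$ circuit surrounds $B_r$ within $B_{2r}$ with probability at least $c$. The same holds for $+$ circuits if $r=O(\ell)$.

For the first claim, consider the plane at $s=1/2$, $h=0$. Squares are crossed with probability $1/2$ by symmetry, so (c) and FKG give the circuit. Lowering $s$ only helps, and Eq. (7) handles the conditioning. For the second claim, color a critical FK circuit $+$, and apply Eqs. (8) and (7).

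By FKG, conditioning on such a circuit shifts the law in $B_{4r}$ stochastically towards its color. Strassen's coupling theorem therefore provides a random transformation $\omega\mapsto\omega'$, which we call a *move* at $B_r$, with three properties:

1. It changes only tiles of $B_{4r}$, and only to the chosen color.
2. It produces a circuit of that color around $B_r$.
3. If the law of $\omega$ is at most $\lambda P$, the law of $\omega'$ is at most $C\lambda P$.

Moves leave the marks unchanged. They give the doubling bounds

$$D^-(2r)\le CD^-(r)\ \ \text{for } r=O(R),\qquad \Pi(2r)\le C\Pi(r)\ \ \text{for } r=O(\ell). \tag{10}$$

To prove these, cover $B_{2r}$ by a bounded number $k$ of discs $B_{r/4}(x_i)$. Apply $-$ moves at them in turn, obtaining $\omega_0\ge\omega_1\ge\dots\ge\omega_k$. By (T2), $f(\omega_k)\le f^-_{B_{2r}}(\omega_0)$. Moreover,

$$f(\omega_{i-1})-f(\omega_i)\le\big(f-f^-_{B_r(x_i)}\big)(\omega_{i-1}),$$

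and the right side has mean at most $C^kD^-(r)$. Summing over $i$ proves the first bound. The same argument applies to $D^+$ when $r=O(\ell)$, which gives the second.

## IV. REAL-SPACE RENORMALIZATION OF PIVOTAL PROBABILITIES

### A. Separation

Fix a small $\delta>0$, and let $\mathcal A_r=\{r/2<|x|<3r/2\}$. Choose $O(1/\delta)$ sites $z$ along $\partial B_r$ so that each point of the circle is within $\delta r$ of one of them. Let $G_\delta(r)$ be the event that none of the annuli $B_{r/8}(z)\setminus B_{3\delta r}(z)$ has four alternating arms. For $r_0(\delta)\le r=O(\ell)$ and small $t$, Eqs. (7) and (9) give

$$P\big(G_\delta(r)^c\mid\text{coloring outside }\mathcal A_r\big)\le C\delta^{13/8}. \tag{11}$$

A *crosscut* is a path in $\mathcal A_r$ with both ends on its boundary. The Appendix proves the following deterministic statement.

**(T3)** Suppose that $G_\delta(r)$ holds and both colors cross $\mathcal A_r$. Any finite family of monochromatic crosscuts can be rerouted within $\mathcal A_r$, keeping colors and endpoints, so that each point of a new path on $\partial B_r$ is at distance at least $\delta r$ from all new paths of the other color.

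### B. Gluing

Let $S\subset B_{r/3}$ be a connected set of tiles, possibly random or empty, determined by the colors and marks in $B_{r/2}$. Let $H_\delta(S)$ be the event that four monochromatic paths join $S$ to $\partial B_r$ within $B_r$, such that

- their endpoints alternate in color around the circle, and
- each endpoint is at distance at least $\delta r$ from the paths of the other color.

We claim that, for $r_0(\delta)\le r\le\ell$ and small $t$,

$$P(S\text{ is pivotal})\ge c(\delta)\,P(H_\delta(S))\,\Pi(r). \tag{12}$$

*Proof.* Let $O=\{B_{2r}\text{ is pivotal}\}\cap G_{\delta_0}(6r)$. If $B_{2r}$ is pivotal then so is $B_{9r}$, and the latter event is determined outside $B_{9r}$. For a small absolute constant $\delta_0$, Eqs. (10) and (11) therefore give

$$P(O)\ge\Pi(2r)-C\delta_0^{13/8}\,\Pi(9r)\ge\tfrac12\Pi(r).$$

Since $O$ is determined outside $B_{2r}$, Eq. (7) gives

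$$P(O\cap H_\delta(S))\ge c\,P(H_\delta(S))\,\Pi(r). \tag{13}$$

On $O$, take the closed paths $\Gamma^\pm$ of (T1) and reroute them in $\mathcal A_{6r}$ by (T3). This takes place inside a disc, so their homology classes are unchanged.

Each excursion outside $B_{6r}$, closed up inside that disc, defines a homology class. The class of $\Gamma^\pm$ is the sum of the classes of its excursions. Hence some $+$ excursion $\gamma^+$ and some $-$ excursion $\gamma^-$ have classes with nonzero intersection number. As the excursions are disjoint, their endpoints alternate on $\partial B_{6r}$. Each endpoint is at distance at least $6\delta_0r$ from the other excursion.

On $O\cap H_\delta(S)$, join these four endpoints to the inner endpoints of matching color, in cyclic order. Use spirals of bounded winding whose angle is linear in the radius. Their angular gaps are at least $\delta'=\min(\delta,\delta_0)$. Each spiral thus stays at distance $c\delta'r$ or more from every spiral, inner path and excursion of the other color.

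Cover the spirals by discs of radius $c'\delta'r$ centered on a fixed grid of comparable spacing, with $c'$ small. At each disc, apply a move of the color of its spiral. Moves of opposite colors act on disjoint sets. No move alters $S$ or damages the inner paths or the excursions.

Filling the new circuits makes the spirals monochromatic, and by (T2) it does not change $f_S^\pm$. The excursions, spirals and inner paths then close up through $S$, with the classes of $\gamma^\pm$. By (T1), $S$ is pivotal after the moves.

The length of the list of moves, and the number of possible lists, are bounded in terms of $\delta$. Fix a list. The probability that $O\cap H_\delta(S)$ occurs and calls for this list is at most the probability that $S$ is pivotal after the list is applied to a sample of $P$. By property 3, this is at most $C(\delta)P(S\text{ is pivotal})$. Summing over lists and using Eq. (13) proves Eq. (12). ∎

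### C. Recursion relation

Fix a large $K$, and let $r=Km\le\ell$ with $m\ge m_0(K)$.

If $B_m$ is pivotal, then so is $B_r$. In addition $A(2m,r/2)$ occurs, because (T1) supplies two noncontractible excursions with alternating endpoints, as above. Equations (7) and (9) give $\Pi(m)\le CK^{-21/8}\Pi(r)$.

Conversely, on $A(m,2r)\cap G_\delta(r)$, reroute the four arms by (T3) and stop them when they first hit $\partial B_r$. Paths of opposite colors are disjoint, so the endpoints still alternate, and $H_\delta(B_m)$ occurs. By Eqs. (9) and (11),

$$P(H_\delta(B_m))\ge P(A(m,2r))-C\delta^{13/8}P(A(m,r/3))\ge cK^{-21/8}$$

for a small $\delta$ independent of $K$. With Eq. (12), we obtain

$$cK^{-21/8}\,\Pi(Km)\le\Pi(m)\le CK^{-21/8}\,\Pi(Km).$$

Given $\eta>0$, choose $K$ with $K^\eta\ge\max(C,1/c)$. Iterate, using Eq. (10) for the last incomplete step. For $r_0(\eta)\le m\le\ell$ and small $t$,

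$$c_\eta\,(m/\ell)^{21/8+\eta}\le\frac{\Pi(m)}{\Pi(\ell)}\le C_\eta\,(m/\ell)^{21/8-\eta}. \tag{14}$$

### D. Response to diagonal connections

Let $y$ be the face centered at $(\frac12,\frac12)$. Russo's formula and translation invariance give $\partial_sF=L^2I_s$, where $I_s=E(f_y^+-f_y^-)$.

For a fixed large $r_0$, we have $I_s\le2\Pi(r_0)$. For the converse, consider the spin pattern in $B_{r_0}$ with $\sigma_x=\operatorname{sign}[(x_1-\frac12)(x_2-\frac12)]$. It has probability at least $c(r_0)$. Staircase paths along the diagonals then realize $H_{1/10}(\{y\})$, whatever the face colors. Equation (12) gives $I_s\ge c(r_0)\Pi(r_0)$. Since $\eta$ in Eq. (14) is arbitrary,

$$I_s=t^{21/8+o(1)}\,\Pi(\ell). \tag{15}$$

## V. RESPONSE TO THE FIELD

We have $\partial_hF=L^2I_h$, where $I_h=\operatorname{Cov}(\sigma_0,f)\ge0$. In this section we prove

$$I_h=t^{1/8+o(1)}\,\Pi(\ell). \tag{16}$$

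### A. Upper bound

Take $r_0$ from Eq. (14) with $\eta=5/8$. Let $r_k=2^kr_0$, and choose $n$ with $R\le r_n<2R$. Let $X_k$ be the conditional mean of $\sigma_0$ given the colors outside $B_{r_k}$, and put $X_{-1}=\sigma_0$.

By (f), the range of $X_k$ has length at most $2\theta_{r_k}\le Cr_k^{-1/8}$. Since $X_k$ is an average of values of $X_{k-1}$, we get $|X_{k-1}-X_k|\le Cr_k^{-1/8}$. The colors outside $B_{r_k}$ determine $f^-_{B_{r_k}}$, and given them, $X_{k-1}-X_k$ has mean zero. Therefore

$$\operatorname{Cov}(X_{k-1}-X_k,f)=E\big[(X_{k-1}-X_k)(f-f^-_{B_{r_k}})\big]\le Cr_k^{-1/8}D^-(r_k).$$

The remainder $X_n$ depends only on the $O(R)$ spins $\sigma_z$ adjacent to $B_{r_n}$, and $\theta_{r_n}\sum_z\sigma_z-X_n$ is increasing. By FKG, translation invariance and (e),

$$\operatorname{Cov}(X_n,f)\le CR\,\theta_{r_n}I_h\le CR^2e^{-c\ln^2(1/t)}I_h\le\tfrac12I_h .$$

Adding these bounds gives $I_h\le C\sum_{k=0}^nr_k^{-1/8}D^-(r_k)$.

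For $r_k\le\ell$, Eq. (14) gives $D^-(r_k)\le C(r_k/\ell)^2\Pi(\ell)$. For $r_k>\ell$, Eq. (10) gives $D^-(r_k)\le C(r_k/\ell)^C\Pi(\ell)$. Thus

$$I_h\le C(R/\ell)^C\,\ell^{-1/8}\,\Pi(\ell).$$

Since $R/\ell=\ln^3(1/t)$, this is the upper bound in Eq. (16).

### B. Lower bound

Mark each site independently with probability $1-e^{-2h}$. Let $\mathcal C_x$ be the FK cluster of $x$, and let $g_x$ be the event that it contains a marked $+$ site. In the Edwards–Sokal coupling [26], the clusters with no such site receive independent fair signs. Hence

$$\operatorname{Cov}(\sigma_x,f)=\operatorname{Cov}(\mathbf 1_{g_x},f)+\tfrac12E\big[(f^+_{\mathcal C_x}-f^-_{\mathcal C_x})\mathbf 1_{g_x^c}\big].$$

The event $g_x$ is increasing in the spins and marks, so the first term is nonnegative. It follows that

$$I_h\ge\tfrac12P(\mathcal C_x\text{ is pivotal},\ g_x^c). \tag{17}$$

Put $r=\ell$ and $u=\lfloor r/20\rfloor$. Let $S$ be the innermost FK cluster that lies in $B_{5u}$, contains an open circuit around $B_u$, and has at least $c_0r^{15/8}$ sites. If there is none, set $S=\varnothing$. We claim that, for small absolute constants $c_0$ and $\delta$,

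$$P(H_\delta(S))\ge c. \tag{18}$$

By Eqs. (7) and (8), we may prove this for the critical zero-field model in $\Lambda=[-3r,3r]^2$ with free boundary conditions.

We first show that $S$ exists with probability at least $c$. Let $N$ count the sites of $B_u$ joined by open paths to $\partial B_{3u}$. The one-arm bound in (b), applied for the second moment in two disjoint discs, gives

$$EN\ge cu^{15/8},\qquad EN^2\le C\sum_{x,x'\in B_u}(1+|x-x'|)^{-1/4}\le Cu^{15/4}.$$

So $N\ge c_0r^{15/8}$ with probability at least $c$. By FKG and (b), we may also require an open circuit in $B_{3u}\setminus B_{2u}$, and then a dual circuit in $B_{5u}\setminus B_{4u}$, each at constant cost. These events imply $S\ne\varnothing$.

Next we attach the four paths. Given $S$, the spins in the outer component of $\Lambda\setminus S$ form an Ising model with free boundary conditions. Choose four horizontal strips $T_j$ within $|x_2|\le u/2$, of height about $u/10$ and separated by about $u/10$. Follow the top and bottom rows of $T_j$ leftwards from the right side of $\Lambda$ until each reaches a neighbor of $S$.

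These two segments, the right side of $\Lambda$, and $S$ enclose a topological rectangle $\Omega_j\subset T_j\cup B_{5u+2}$. The four rectangles are disjoint. Each has two free sides, one along $S$ and one on $\partial\Lambda$. These sides are joined by at least $cu$ disjoint rows of length at most $Cu$, so their extremal distance is bounded.

By (b) and monotonicity in boundary conditions, $\Omega_j$ has a nearest-neighbor crossing of either prescribed color with probability at least $c$, given all spins outside it. Prescribe the colors $+,-,+,-$, and stop the crossings at $\partial B_r$. This proves Eq. (18).

With probability $1-o(1)$, no site of $B_r$ is marked, and this event is independent of the colors and edge marks. Sum Eq. (17) over $x\in B_r$ and apply Eqs. (12) and (18):

$$Cr^2I_h\ge c\,r^{15/8}P(S\text{ is pivotal})\ge c\,r^{15/8}\,\Pi(r).$$

Hence $I_h\ge c\,\ell^{-1/8}\Pi(\ell)$, which completes the proof of Eq. (16).

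## VI. SCALING EXPONENTS

### A. The threshold

The unknown factor $\Pi(\ell)$, which carries all the dependence on larger scales, cancels between Eqs. (15) and (16). Uniformly in the range (6),

$$\frac{\partial_sF}{\partial_hF}=t^{21/8-1/8+o(1)}=t^{5/2+o(1)}. \tag{19}$$

Fix $0<\eta<1/4$ and take $t$ small. Consider the segment $h=\lambda(\frac12-s)$, $0\le s\le\frac12$, along which $dF/ds=\partial_sF-\lambda\,\partial_hF$. For $\lambda=t^{5/2\pm\eta}$, it lies in the range (6).

For $\lambda=t^{5/2-\eta}$ the derivative is nonpositive. Equation (5) then gives $F(0,\lambda/2)\ge1$ for every $L\ge t^{-2}$, and (a) forces $h_c\le\lambda/2$.

For $\lambda=t^{5/2+\eta}$ the derivative is nonnegative. Then $F(0,\lambda/2)\le1$ for every such $L$, and (a) forces $h_c\ge\lambda/2$. Thus

$$\tfrac12t^{5/2+\eta}\le h_c\le\tfrac12t^{5/2-\eta}.$$

Since $t=(\varepsilon-\varepsilon_c)/4$ and $\mu=2\varepsilon+2h$, this proves Eq. (2).

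### B. The critical density

The GHS inequality gives $\langle\sigma_0\rangle_h\le\chi h$. For a lower bound, keep the field only in $B_R$, and write $M_R=\sum_{x\in B_R}\sigma_x$. The Griffiths inequalities and (e) give, for $h=h_c$,

$$\langle\sigma_0\rangle_h\ge\frac{\langle\sigma_0e^{hM_R}\rangle_0}{\langle e^{hM_R}\rangle_0}\ge e^{-ChR^2}\,h\,\langle\sigma_0M_R\rangle_0=(1-o(1))\,\chi h .$$

Therefore $2\rho_c-1=(1+o(1))\chi h_c=t^{-7/4+5/2+o(1)}$, which is Eq. (3).

### C. The exponent $\nu$

We now fix $\varepsilon$, set $s=0$, and let $L$ grow. With $M=\sum_x\sigma_x$,

$$\partial_\mu W_L=\tfrac14\operatorname{Cov}(f,M)\le\tfrac14\sqrt{\operatorname{Var}M}.$$

This is the argument of Chayes, Chayes, Fisher and Spencer [27].

Two distant spins are conditionally independent given the exterior of the discs of radius $|x-x'|/3$ around them. By (f), for every $h$,

$$|\operatorname{Cov}(\sigma_x,\sigma_{x'})|\le4\,\theta^2_{|x-x'|/3}.$$

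For $\beta<0$ the same holds with $\theta$ evaluated at $|\beta|$, because flipping one sublattice in each disc gives a ferromagnet in a staggered field. Hence $\operatorname{Var}M\le CL^2$ for $|\beta|<\beta_c$, and $\operatorname{Var}M\le CL^{15/4}$ at $\beta_c$. Always $\operatorname{Var}M\le L^4$. These give the upper bounds in Eq. (4).

For the lower bounds, take $\beta\ge\beta_c$ and $h=0$. By (b) and monotonicity, an open circuit surrounds $B_{L/8}$ within $B_{L/4}$ with probability at least $c$. Given the outermost one, the origin is joined to it with probability at least $\theta_{L/4}$. By FKG and (b), open horizontal and vertical cycles through $B_{L/8}$ can be added at constant cost.

The cluster $\mathcal C_0$ then wraps in both directions, so it is pivotal. Equation (17), which holds for any $\beta,h\ge0$, gives $\partial_\mu W_L\ge cL^2\theta_{L/4}$. Finally, $\theta_{L/4}\ge c$ for $\beta>\beta_c$, and $\theta_{L/4}\ge cL^{-1/8}$ at $\beta_c$. This proves Eq. (4).

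## VII. CONCLUSIONS AND DISCUSSION

We have determined how the percolation line of the EWSP model leaves the liquid–gas critical point. Its exponent $5/2$ is the difference between the four-arm dimension $21/8$ and the spin dimension $1/8$, and the critical density has exponent $3/4$. At the same point $\nu$ jumps from $1/2$, the rounding exponent of a first-order transition, through $8/15$ to at least $1$. The smooth curve $\nu(\varepsilon)$ obtained from small blocks in Ref. [1] therefore cannot persist in the thermodynamic limit.

The thresholds quoted in Ref. [1] give an informal comparison with Eq. (2):

| $\varepsilon$ | $p_c$ from Ref. [1] | $(\mu_c-2\varepsilon)/(\varepsilon-\varepsilon_c)^{5/2}$ | $(\mu_c-2\varepsilon)/(\varepsilon-\varepsilon_c)^{15/8}$ |
|---|---|---|---|
| $-0.7$ | 0.2141 | 0.086 | 0.089 |
| $-0.2$ | 0.4683 | 0.089 | 0.118 |
| $0$ | 0.5927 | 0.091 | 0.130 |

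The ratio is nearly constant for the exponent $5/2$, although these points lie far from $\varepsilon_c$. They play no part in the proof.

Several questions remain open. We have not replaced the $o(1)$ in Eq. (2) by an amplitude. We have not proved the expected value $\nu=4/3$ for $\varepsilon>\varepsilon_c$. Our arguments also do not cover strong repulsion, $\varepsilon\ge|\varepsilon_c|$.

## APPENDIX: DERIVATION OF THE SEPARATION PROPERTY (T3)

*Proof.* Perturb the boundary circles slightly, if necessary, so that they meet the interfaces transversally. Call the interface crosscuts of $\mathcal A_r$ *arcs*. Since both colors cross the annulus, at least two arcs join its inner and outer circles. The arcs therefore cut $\mathcal A_r$ into Jordan domains, which we call *pieces*.

Each piece has a thin collar of a single color along its boundary. A monochromatic crosscut lies in one piece and has the color of its collar.

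Assign to each piece one of its boundary arcs. A piece that touches both circles receives the crossing arc on its clockwise side. Any other piece receives the arc that cuts it off from the opposite circle. Every arc is then assigned to exactly one of its two adjacent pieces.

The endpoints of a monochromatic crosscut can be joined along the collar of its piece in two ways. Replace the crosscut by the route that avoids the assigned arc. Each arc is now followed on at most one side, and hence by paths of at most one color.

Suppose that a point of a new path on $\partial B_r$ were within $\delta r$ of a new path of the other color. Both points are far from the boundary circles, so both paths are following arcs there, and these arcs are distinct. The two arcs then enter $B_{3\delta r}(z)$ for one of the chosen sites $z$, while their four ends lie outside $B_{r/8}(z)$.

This gives four disjoint interface crossings of $B_{r/8}(z)\setminus B_{3\delta r}(z)$. The color changes across every such crossing, so that annulus has four alternating arms. This contradicts $G_\delta(r)$. ∎
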